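\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\X{\mathfrak{X}}
\def\P{\mathcal{P}}
\def\L{\mathcal{L}}
\def\W{\mathcal{W}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\G{\mathcal{G}}
\def\n{\mathbf{n}}
\def\one{\mathbf{1}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

\title[The square-root bound for Anosov flows]{The square-root bound on decay of correlations\\ for generic volume-preserving Anosov flows\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider volume-preserving Anosov flows on closed three-manifolds. For a $C^\infty$ generic flow with minimum expansion rate $\lambda_{\min}$, we show that correlations of smooth functions have a finite resonance expansion with remainder $O(\mu^t)$ for every $\mu>\lambda_{\min}^{-1/2}$. With any prescribed loss in the exponent $1/2$, this holds on an open and dense set of flows. The bound was known for generic expanding semi-flows and for contact Anosov flows. We deduce it from an optimal estimate for the oscillatory integral operator whose phase is the non-smooth temporal distance function. The same estimate shows that the semi-classical zeta function of a generic flow has no zeros of large imaginary part in $\re s\ge\varepsilon$.
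\end{abstract}
\maketitle

\section{Introduction}

For an Anosov diffeomorphism, correlations of smooth functions have an asymptotic expansion whose remainder is controlled by the rates of hyperbolicity. The corresponding question for flows is harder, because the time-$t$-map is neutral along the orbits. In \cite{T1}, Tsujii answered it for a model, the suspension semi-flows of angle-multiplying maps. For a generic ceiling function, he bounded the essential spectral radius of the Perron-Frobenius operator by $\lambda_{\min}^{-t/2}$. His goal was the case of Anosov flows, and he expected essential difficulties when the stable foliation is not smooth.

The square-root bound was later proved for contact Anosov flows \cite{T2} and refined to a band structure of the spectrum \cite{FT}. These arguments use the smoothness of $E^s\oplus E^u$, which is destroyed by a generic perturbation. Without it, there is by now a good qualitative theory in dimension three. Following Dolgopyat \cite{Do} and Liverani \cite{Li}, exponential mixing was proved for generic volume-preserving flows by Tsujii \cite{T3}, and for all mixing $C^\infty$ flows by Tsujii and Zhang \cite{TZ1}. (See \cite{TZ2} for perturbations of the time-$1$-map.) The rates in these results are small constants that are not determined by the expansion rates. To our knowledge, the square-root bound has not been proved for any open set of Anosov flows.

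In this paper we prove it for generic volume-preserving Anosov flows in dimension three. Let $M$ be a closed connected Riemannian $3$-manifold with volume $m$. Let $\X$ be the space of $C^\infty$ Anosov vector fields preserving $m$, with the $C^\infty$ topology. For $X\in\X$ with flow $f^t$, we put
\[
\chi_{\min}=\lim_{t\to\infty}\frac1t\min_{p}\log\|Df^t|_{E^u_p}\|,\qquad
\chi_{\max}=\lim_{t\to\infty}\frac1t\max_{p}\log\|Df^t|_{E^u_p}\|,
\]
and $\lambda_{\min}=e^{\chi_{\min}}$. The Perron-Frobenius operator is $\P^t\varphi=\varphi\circ f^{-t}$. Let $H^k$ denote the Sobolev spaces. It is known \cite{BL,FS} that, for each $\gamma>0$ and sufficiently large $k$, the resolvent
\[
R(s)=\int_0^\infty e^{-st}\P^t\,dt:H^k(M)\to H^{-k}(M)
\]
extends meromorphically from $\re s>0$ to $\re s>-\gamma$ with poles of finite rank. The poles are the \emph{resonances}.

To state the results, we introduce an exponent that measures the non-integrability of $E^s\oplus E^u$. For $p\in M$, let $\gamma^s(z)$ and $\gamma^u(y)$ be the strong stable and unstable curves through $p$, parametrized by arc length. For $(z,y)$ in a small square $Q_0=[-c,c]^2$, the points
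\[
P^u(z,y)=W^u_{loc}(\gamma^s(z))\cap W^{cs}_{loc}(\gamma^u(y)),\qquad
P^s(z,y)=W^s_{loc}(\gamma^u(y))\cap W^{cu}_{loc}(\gamma^s(z))
\]
lie on one local orbit. The \emph{temporal distance} $\Delta_p(z,y)$ is defined by $P^s=f^{\Delta_p}(P^u)$. For a real continuous function $\Phi$ on a rectangle $I\times J$, let $\n(\Phi;I\times J)\le1$ be the norm of the operator
\[
u\mapsto\frac1{|I|}\int_Ie^{i\Phi(z,y)}u(z)\,dz
\]
from $L^2(I)$ to $L^2(J)$, both taken with the normalized Lebesgue measure. We define
\[
\beta(X)=\liminf_{\nu\to\infty}\frac{-\log\sup_p\n(\nu\Delta_p;Q_0)}{\log\nu}.
\]
We always have $0\le\beta(X)\le1/2$ (Remark \ref{re:half}). The main results are the following.

\begin{theorem}\label{th:main1}
Let $X\in\X$ and $0<\gamma<\beta(X)\chi_{\min}$. There are only finitely many resonances $s_j$ with $\re s_j\ge-\gamma$. For some $k$ and $C$, and for all $t\ge0$,
\begin{equation}\label{eq:exp}
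\Big|\int\varphi\cdot\psi\circ f^t\,dm-\sum_{j,l}H_{j,l}(\varphi,\psi)\,t^le^{s_jt}\Big|\le Ce^{-\gamma t}\|\varphi\|_{H^k}\|\psi\|_{H^k},
\end{equation}
where the sum is finite and the $H_{j,l}$ are bilinear forms of finite rank. Moreover, there is a Hilbert space $W$ with $H^k\subset W\subset H^{-k}$ on which $\P^t$ is bounded and has essential spectral radius at most $e^{-\gamma t}$.
\end{theorem}

\begin{theorem}\label{th:main2}
For each $\varepsilon>0$, there is an open and dense subset of $\X$ on which $\beta(X)\ge1/2-\varepsilon$.
\end{theorem}

A flow in $\X$ that is not mixing is a suspension with constant ceiling, so that $\Delta_p\equiv0$ and $\beta(X)=0$. Hence we obtain the following counterpart of \cite[Corollary 1.3]{T1}.

\begin{corollary}\label{cor}
For $X$ in a residual subset of $\X$, the flow is mixing and, for every $\lambda_{\min}^{-1/2}<\mu<1$, the conclusions of Theorem \ref{th:main1} hold with $e^{-\gamma}=\mu$.
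\end{corollary}

The constant cannot be improved in general: for geodesic flows on closed hyperbolic surfaces, infinitely many resonances lie on the line $\re s=-\chi_{\min}/2$.

The exponent $\beta(X)$ also controls zeta functions. For a prime closed orbit $o$, let $T_o$ be its period and $\Lambda_o>1$ the modulus of its unstable multiplier. For $0\le\vartheta\le1$, put
\[
\zeta_\vartheta(s)=\prod_o\big(1-\Lambda_o^{-\vartheta}e^{-sT_o}\big)^{-1},\qquad
\sigma(\vartheta,\beta)=\max_{\chi\in\{\chi_{\min},\chi_{\max}\}}(1-\vartheta-\beta)\chi .
\]

\begin{theorem}\label{th:zeta}
For $X\in\X$ and $\sigma_0>\sigma(\vartheta,\beta(X))$, there is $\nu_0$ such that $\zeta_\vartheta$ extends holomorphically and without zeros to $\{\re s\ge\sigma_0,\ |\im s|\ge\nu_0\}$.
\end{theorem}

The semi-classical zeta function of \cite{FT} is $1/\zeta_{1/2}$ times a factor that is holomorphic and nonzero on $\re s>-\chi_{\min}/2$. Since $\sigma(1/2,1/2)=0$, for a generic flow it has no zeros of large imaginary part in $\re s\ge\varepsilon$, for any $\varepsilon>0$. For contact flows this is a part of the theorem of Faure and Tsujii. We prove Theorem \ref{th:zeta} in Appendix \ref{sec:apd1}.

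The main point of the paper is Theorem \ref{th:main2}. The function $\Delta_p$ is in general not differentiable, so the rate $\nu^{-1/2}$ is not accessible by integration by parts. We use instead the \emph{templates} of \cite{T3}, which describe $\Delta_p$ at small scales. We show that the norms $\n$ are almost sub-multiplicative, so that a nearly optimal bound at one large scale propagates to all scales. This gives an open condition. We verify it after a random time change, by estimating high moments of the operator.

Several ideas are borrowed. Section \ref{sec:templ} is a version of arguments in \cite{T3,TZ1}, and random time changes of templates are used in \cite{T3} to get decay of scalar oscillatory integrals with a small exponent. Theorem \ref{th:main1} follows the principle of Dyatlov and Zahl \cite{DZ} that an uncertainty estimate gives a spectral gap of the same size. Lemma \ref{lm:sub} is modeled on the sub-multiplicativity found by Dyatlov and Jin \cite{DJ} for discrete Cantor sets, which is combined with randomness in \cite{EH}.

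\begin{remark}
Our argument uses both the dimension and the invariant volume, and we do not treat other Anosov flows. Nor do we reach the gap conjectured in \cite{DP,FW} in terms of topological pressure, which is larger when $\chi_{\min}<\chi_{\max}$. The space $W$ is constructed from the estimate (\ref{eq:exp}) and is not one of the usual anisotropic Sobolev spaces.
\end{remark}

\section{Templates and the temporal distance}\label{sec:templ}

We write $C$ for constants whose value may change, and $A\asymp B$ if $C^{-1}\le A/B\le C$. For a function $u$ on $[0,1]$ and a rectangle $Q=[z,z']\times[y,y']$ of area $|Q|$, we put
\begin{align*}
u^\flat(y)&=u(y)-(1-y)u(0)-yu(1),\\
\Phi[Q]&=\Phi(z',y')-\Phi(z,y')-\Phi(z',y)+\Phi(z,y).
\end{align*}
Two phases are \emph{equivalent} if they differ by a function of $z$ plus a function of $y$. Equivalent phases have the same $\Phi[Q]$ and the same norm $\n$.

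\subsection{Frames}
We use the following standard facts, in which $1/2<\theta<1$ is arbitrary. The bounds are locally uniform in $X$, and the objects depend continuously on $X$.
\begin{itemize}
\item[(F1)] The bundles $E^s$, $E^u$ are $C^\theta$. The bundles $E^{cs}$, $E^{cu}$ and their foliations are $C^{1+\theta}$. (See \cite{HK,Ha}.)
\item[(F2)] For $0\ne v\in E^u_p$, the limit $\gamma_v(y)=\lim_{t\to\infty}f^t\exp^u(y\,Df^{-t}v)$, where $\exp^u$ is the exponential map of the leaves, is a smooth parametrization of $W^u(p)$. It satisfies
\[
f^t\circ\gamma_v=\gamma_{Df^tv},\qquad\gamma_{hv}(y)=\gamma_v(hy),\qquad\gamma_{\gamma_v'(y_0)}(y)=\gamma_v(y_0+y).
\]
Its restriction to a bounded interval depends H\"older continuously on $v$ in the $C^3$ topology. The same holds for $E^s$. (See \cite{KK} and \cite[\S2.2]{T3}.)
\end{itemize}

A \emph{frame} is a pair $e=(e^s,e^u)\in E^s_p\times E^u_p$ with $|m(X,e^s,e^u)|=1$. It is a \emph{unit frame} if $|e^u|=1$. Write $\gamma^s_e$ and $\gamma^u_e$ for the parametrizations in (F2). There is a unique continuous family of frames $e(y)=(e^s(y),(\gamma^u_e)'(y))$ along $\gamma^u_e$ with $e(0)=e$. We define $e^u(z)$ along $\gamma^s_e$ in the same way. We also put $e_h=(h^{-1}e^s,he^u)$ for $h>0$. The flow acts on frames, and the orbit of every frame contains a unit frame.

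Call a $1$-form $\eta$ \emph{horizontal} if $\eta(X)=0$. Then $\eta(e^s(y))$ depends only on the class of $e^s(y)$ in $E^{cs}/\real X$, so it is $C^{1+\theta}$ in $y$. Since $(e_h)^s(y)=h^{-1}e^s(hy)$, Taylor's formula gives
\begin{equation}\label{eq:flat}
\sup_{[0,1]}\big|\eta(e^s(\cdot))^\flat\big|\le C\|\eta\|_{C^2}|e^u|^\theta\qquad\text{if }|e^u|\le C.
\end{equation}

\subsection{Templates}
For a horizontal form $\eta$, we define functions on $[0,1]$ by
\begin{equation}\label{eq:U}
U_e[\eta]=-\int_\real\eta(Df^te^s(\cdot))^\flat\,dt,\qquad
V_e[\eta]=\int_\real\eta(Df^te^u(\cdot))^\flat\,dt .
\end{equation}
They do not change when the flow acts on $e$. For unit frames, there is $c_1>0$ such that
\begin{equation}\label{eq:tail}
\text{the integrands in (\ref{eq:U}) are bounded by }C\|\eta\|_{C^2}e^{-c_1|t|}.
\end{equation}
For $U_e[\eta]$ this follows from contraction when $t>0$ and from (\ref{eq:flat}) when $t<0$. The case of $V_e[\eta]$ is symmetric.

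Take a smooth $1$-form $\alpha$ with $\alpha(X)=1$. The form $\eta_X=L_X\alpha=\iota_Xd\alpha$ is horizontal. The \emph{templates} of $X$ are $U_e=U_e[\eta_X]$ and $V_e=V_e[\eta_X]$. Put $a_e(y)=\alpha(e^s(y))$. Since $\frac d{dt}a_{f^te}(y)=\eta_X(Df^te^s(y))$, we have
\begin{equation}\label{eq:lim}
U_e=\lim_{T\to\infty}(a_{f^{-T}e})^\flat,\qquad a_e^\flat=U_e+O(|e^u|^\theta)\quad\text{if }|e^u|\le C .
\end{equation}
The difference of two choices of $\alpha$ is horizontal, so by (\ref{eq:flat}) the templates do not depend on $\alpha$. In particular they are invariant under smooth volume-preserving conjugacies.

Let $C_X$ be $1$ plus the supremum of $|U_e|$ and $|V_e|$ over all frames. Let $\F=\F(X)$ be the set of \emph{model phases}
\[
\phi(z,y)=Bzy+zU_e(y)+yV_{e'}(z),\qquad(z,y)\in[0,1]^2,
\]
where $e,e'$ are frames and $B=B(\phi)\in\real$. Reversing a vector in a frame shows that $\F=-\F$, and likewise for the two templates separately.

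\begin{lemma}\label{lm:templ}
{\rm(a)} If $\phi\in\F$ and $Q\subset[0,1]^2$ is a rectangle, then $\phi|_Q$, rescaled to $[0,1]^2$, is equivalent to $|Q|\phi'$ for some $\phi'\in\F$.

{\rm(b)} We have $\big|\phi[Q]/|Q|-B(\phi)\big|\le16C_X(1+\log(1/|Q|))$.

{\rm(c)} The templates depend continuously on $X$ and the unit frame. For fixed $X$, the functions $U_e[\eta]$ and $V_e[\eta]$ are H\"older continuous in the unit frame $e$, with a fixed exponent and with constant $C\|\eta\|_{C^2}$.
\end{lemma}

\begin{proof}
By (F2) we have $h^{-1}a_e(y_0+hy)=a_{e(y_0)_h}(y)$. Hence (\ref{eq:lim}) gives
\begin{equation}\label{eq:self}
\big(h^{-1}U_e(y_0+h\,\cdot)\big)^\flat=U_{e(y_0)_h}\qquad\text{for }[y_0,y_0+h]\subset[0,1].
\end{equation}
The same holds for $V_e$, and (a) follows.

By (\ref{eq:self}), a template differs from its chord over an interval $J'$ by at most $C_X|J'|$. So the slopes of its chords over $J\subset J'$ differ by at most $4C_X$ if $|J'|\le2|J|$. Its slope over $J$ is therefore at most $4C_X(1+\log_2(1/|J|))$ in absolute value. For $Q=I\times J$, the quantity $\phi[Q]/|Q|-B$ is the slope of $U_e$ over $J$ plus that of $V_{e'}$ over $I$. This gives (b).

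The integrands in (\ref{eq:U}) are continuous in $(X,e)$, and H\"older continuous in $e$ with constant $Ce^{C|t|}\|\eta\|_{C^2}$. Interpolating this with (\ref{eq:tail}) gives (c).
\end{proof}

\subsection{The temporal distance at small scales}

\begin{proposition}\label{pp:approx}
There is $\theta_1>0$ with the following property. For each $p\in M$ and each rectangle $Q=I\times J\subset Q_0$, there are $\delta\asymp|Q|^{1/2}$, a phase $\phi\in\F$ with $|B(\phi)|\le C\log(1/\delta)$, and identifications of $I$ and $J$ with $[0,1]$ of bounded distortion, under which $\Delta_p$ is equivalent to $\delta^2(\phi+O(\delta^{\theta_1}))$. In particular,
\begin{equation}\label{eq:rect}
|\Delta_p[Q]|\le C|Q|\log(1/|Q|).
\end{equation}
\end{proposition}

\begin{proof}
For a frame $e$, let $\Delta_e$ be the temporal distance in the parameters of $\gamma^s_e$ and $\gamma^u_e$. Let $(z_0,y_0)$ be a corner of $Q$. By the invariance of the strong foliations,
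\[
\Delta_p(z,y)-\Delta_p(z_0,y)-\Delta_p(z,y_0)+\Delta_p(z_0,y_0)
\]
is the temporal distance at the point $P^u(z_0,y_0)$, composed with weak holonomies in each variable. These are uniformly $C^1$ by (F1). We choose a frame $e$ at this point so that $Q$ corresponds to a square $[0,\delta]^2$. Then $\delta^2\asymp|Q|$. We move $e$ by the flow until it is a unit frame. The quadrilateral stays small during this motion, so $\Delta_e$ does not change. It remains to estimate $\Delta_e(z,y)$ for a unit frame $e$ and $0\le z,y\le\delta$.

Choose $\alpha$, from a bounded family, so that it vanishes on $E^s\oplus E^u$ at the base point of $e$. Consider the loop formed by the unstable arc from the base point to $\gamma^u_e(y)$, the stable arc from there to $P^s$, the orbit segment to $P^u$, the unstable arc to $\gamma^s_e(z)$, and the stable arc back. Let $\tilde z$ and $\tilde y$ be the parameter lengths of its second and fourth sides. By (F1), the velocity of each side is within $O(\delta^\theta)$ of $\pm e^s$, $\pm e^u$ or $\pm X$. Since the loop closes, the numbers $\tilde z-z$, $\tilde y-y$ and $\Delta_e(z,y)$ are $O(\delta^{1+\theta})$. Hence the integral of $\alpha$ over the loop is $d\alpha(e^u,e^s)zy+O(\delta^{2+\theta})$.

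The integral of $\alpha$ over the second side is $\tilde za_e(y)+\tilde z^2K(e(y))+O(\delta^3)$, where $K$ is a H\"older function of the frame by (F2). As $a_e(y)=O(\delta^\theta)$, the two stable sides together contribute
\[
z\,(a_e(y)-a_e(0))+O(\delta^{2+\theta_1})
\]
for some $\theta_1>0$. (Here we use $\theta>1/2$.) The unstable sides are treated in the same way, with $a'_e(z)=\alpha(e^u(z))$. The orbit segment contributes $-\Delta_e(z,y)$. Thus
\[
\Delta_e(z,y)=z(a_e(y)-a_e(0))-y(a'_e(z)-a'_e(0))-d\alpha(e^u,e^s)zy+O(\delta^{2+\theta_1}).
\]
By (\ref{eq:lim}), the function $\delta^{-1}a_e(\delta y)=a_{e_\delta}(y)$ is $U_{e_\delta}(y)+O(\delta^\theta)$ plus an affine function. The slope of the latter is $O(\log(1/\delta))$, by the argument for Lemma \ref{lm:templ}(b) applied to $a_e$. The same holds for $a'_e$, and the proposition follows.
\end{proof}

\begin{remark}\label{re:half}
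By (\ref{eq:rect}), we have $\nu\Delta_p=o(1)$ on the strip $|z|\le\nu^{-1}(\log\nu)^{-2}$. Testing the operator on the indicator of this interval shows that $\beta(X)\le1/2$.
\end{remark}

\section{Proof of Theorem \ref{th:main1}}

\subsection{Transfer operators on unstable arcs}
We take a Markov family \cite{Ra}, in the form used in \cite{Do} and \cite[\S3]{TZ1}. It consists of finitely many disjoint sections
\[
\{P^s_i(z,y)\mid(z,y)\in I_i\times J_i\},
\]
where $P_i^s$ is based at a point $p_i$ and $I_i\times J_i\subset Q_0$ is a product of closed intervals containing $0$. The first return time depends only on $y$ and is denoted by $r(y)$. The return map induces an expanding Markov map of class $C^{1+\theta}$ on the disjoint union $\mathbf J$ of the $J_i$.

For an admissible word $a=(a_0,\dots,a_n)$ of length $|a|=n\ge0$, let $g_a:J_{a_n}\to J_{a_0}$ be the inverse branch. The $n$-th return map sends $(z,g_a(y))$ to $(k_a(z),y)$, after a time $r_a(y)$. Put $I_a=k_a(I_{a_0})\subset I_{a_n}$ and $z_a=k_a(0)$. The intervals $I_a$, for the extensions $a$ of a word $b$ by one letter to the left, tile $I_b$. Since $g_a(J_{a_n})$ is a strong unstable arc,
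\begin{equation}\label{eq:roof}
r_a(y)=r_a(0)+\Delta_{p_{a_n}}(z_a,y).
\end{equation}
By invariance of the volume and bounded distortion, $|g'_a|\asymp|I_a|$, and $|g'_a|/|I_a|$ is bounded in $C^\theta$. As $|a|\to\infty$,
\begin{equation}\label{eq:rate}
\chi_{\min}-o(1)\le\frac{\log(1/|I_a|)}{r_a(0)}\le\chi_{\max}+o(1).
\end{equation}
Since $\sum_{|a|=n}|I_a|$ is bounded, it follows that
\begin{equation}\label{eq:sum}
\sum_a|I_a|^{\vartheta+t}e^{-\sigma r_a(0)}<\infty\qquad\text{if }\sigma>\sigma(\vartheta,t).
\end{equation}

For $s\in\mathbb C$, we put
\[
G_a=|g'_a|^\vartheta e^{-sr_a},\qquad\L_au=G_a\cdot u\circ g_a,\qquad\L=\sum_{|a|=1}\L_a,
\]
where $G_a$ and $\L_au$ are extended by zero outside $J_{a_n}$. Then $\L^n=\sum_{|a|=n}\L_a$.

\begin{proposition}\label{pp:L}
Let $1/2<\kappa<1$ and $\sigma(\vartheta,\beta(X))<\sigma_0<\sigma_1$. There are $C,\tau,\nu_0>0$ such that
\[
\|\L^n\|_{H^\kappa(\mathbf J)\to H^\kappa(\mathbf J)}\le|s|^Ce^{-\tau n}
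\]
for all $n\ge0$, whenever $\sigma_0\le\re s\le\sigma_1$ and $|\im s|\ge\nu_0$.
\end{proposition}

\subsection{The proof of Proposition \ref{pp:L}}
Take $\theta>\kappa$, and $\beta<\beta(X)$ with $\sigma(\vartheta,\beta)<\sigma_0$. By conjugation we may suppose $s=\sigma+i\nu$ with $\nu>0$ large. We use the norm
\[
\|u\|_\nu^2=\|u\|_{L^2}^2+\nu^{-2\kappa}[u]^2,\qquad
[u]^2=\sum_i\iint_{J_i\times J_i}\frac{|u(y)-u(y')|^2}{|y-y'|^{1+2\kappa}}\,dy\,dy'.
\]
Let $\mathcal A$ be the set of words $a$ such that $|I_a|\le1/\nu$ and no proper suffix of $a$ has this property. For $x\in\mathbb C$, put
\[
\W_x=\sum_{a\in\mathcal A}x^{|a|}\L_a,\qquad\mathcal M_x=\sum_{|I_a|>1/\nu}x^{|a|}\L_a .
\]
Decomposing each word from the right, we get $\sum_nx^n\L^n=\sum_k\W_x^k\mathcal M_x$ for small $x$. The words in these two sums have length $O(\log\nu)$, so $\|\mathcal M_x\|_\nu\le\nu^C$ for $|x|\le2$. We will show that $\|\W_x\|_\nu\le1/2$ for $|x|\le e^\tau$, if $\tau$ is small. The proposition then follows from Cauchy's estimate in $x$.

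For $a\in\mathcal A$ we have $|I_a|\asymp1/\nu$. By (\ref{eq:rate}) and $\sigma>\sigma(\vartheta,\beta)$, there are $\tau,\tau'>0$ such that
\begin{equation}\label{eq:weight}
|x|^{|a|}\,|I_a|^{\vartheta-1}e^{-\sigma r_a(0)}\le\nu^{\beta-\tau'}\qquad\text{for }a\in\mathcal A,\ |x|\le e^\tau .
\end{equation}
Fix a letter $i$ and write $I$, $J$, $\Delta$ for $I_i$, $J_i$, $\Delta_{p_i}$. The intervals $I_a$, for the words $a\in\mathcal A$ ending with $i$, tile $I$. So the restriction $F$ of $\W_xu$ to $J$ is
\[
F(y)=\int_Ie^{-i\nu\Delta(z,y)}h(z,y)\,dz,
\]
where
\[
h(z,y)=\frac{x^{|a|}}{|I_a|}\,e^{i\nu\Delta(z,y)}G_a(y)\,u(g_ay)\qquad\text{for }z\in I_a.
\]
By (\ref{eq:rect}), the function $\nu(\Delta(z,\cdot)-\Delta(z_a,\cdot))$ has $C^\theta$ norm $O(\log\nu)$ for $z\in I_a$. By (\ref{eq:roof}) and (\ref{eq:weight}), it follows that
\[
\|h(z,\cdot)\|_{H^\kappa}\le C\nu^{\beta-\tau'}(\log\nu)\|u\circ g_a\|_{H^\kappa}.
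\]
The intervals $g_a(J)$ have length $\asymp1/\nu$, and they have bounded overlap because nested ones come from words whose lengths differ by a bounded amount. A change of variables therefore gives
\begin{equation}\label{eq:A}
A:=\Big(\int_I\|h(z,\cdot)\|_{H^\kappa}^2dz\Big)^{1/2}\le C\nu^{\beta-\tau'}(\log\nu)\|u\|_\nu .
\end{equation}

Extend $h(z,\cdot)$ to a periodic function of comparable norm and expand it in a Fourier series $\sum_kh_k(z)e_k(y)$. Since $\kappa>1/2$, we have $\sum_k\|h_k\|_{L^2}\le CA$. Applying the bound $\n(\nu\Delta_{p_i};Q_0)\le\nu^{-\beta}$ to each $h_k$, we get
\begin{equation}\label{eq:L2}
\|F\|_{L^2}\le C\nu^{-\beta}A .
\end{equation}

Next we estimate $\nu^{-2\kappa}[F]^2$. The pairs with $|y-y'|\ge1/\nu$ contribute at most $C\|F\|_{L^2}^2$. For $0<t<1/\nu$, write $F(y+t)-F(y)=F_1(y)+F_2(y)$ with
\begin{align*}
F_1(y)&=\int_Ie^{-i\nu\Delta(z,y)}\big(h(z,y+t)-h(z,y)\big)\,dz,\\
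F_2(y)&=\int_Ie^{-i\nu\Delta(z,y)}\big(e^{-i\nu(\Delta(z,y+t)-\Delta(z,y))}-1\big)h(z,y+t)\,dz .
\end{align*}
For $F_1$ we only use the Schwarz inequality in $z$. Its contribution is at most $C\nu^{-2\kappa}A^2\le C\nu^{-2\beta}A^2$, because $\beta<1/2<\kappa$.

By (\ref{eq:rect}), the middle factor in $F_2$ has $C^\theta$ norm $O(\nu t\log(1/t))$ as a function of $z$, uniformly in $y$. Expand it as $\sum_lc_l(y)e_l(z)$. Then
\[
\sum_l(1+|l|)^{2\kappa}|c_l(y)|^2\le C(\nu t\log(1/t))^2 .
\]
We have $F_2=\sum_lc_lF_{2,l}$, where $F_{2,l}$ is defined like $F$ with $e_l(z)h(z,y+t)$ in place of $h$. The bound (\ref{eq:L2}) holds for each $F_{2,l}$. By the Schwarz inequality in $l$,
\[
\|F_2\|_{L^2}\le C\nu t\log(1/t)\,\nu^{-\beta}A .
\]
Since $\kappa<1$, the contribution of $F_2$ is at most $C(\log\nu)^2\nu^{-2\beta}A^2$. With (\ref{eq:A}), we conclude that $\|\W_x\|_\nu\le C\nu^{-\tau'}(\log\nu)^2\le1/2$. \qed

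\subsection{The end of the proof}
Let $\vartheta=1$ and $\gamma<\gamma'<\beta(X)\chi_{\min}$. In the coordinates $f^tP^s_i(z,y)$, $0\le t<r(y)$, the volume is $\varpi(z,y)\,dz\,dy\,dt$ with $\varpi$ of class $C^\theta$. Put
\[
\varphi_s=\varpi\int_0^{r(y)}e^{st}\varphi(f^tP^s)\,dt,\qquad\psi_s=\int_0^{r(y)}e^{-st}\psi(f^tP^s)\,dt .
\]
For $\re s>0$, we sort the orbit segments by their itineraries and get
\[
\int R(s)\varphi\cdot\psi\,dm=E(s)+\sum_{|a|\ge1}\int_{I_{a_0}}\int_{J_{a_n}}\L_a(\varphi_s(z,\cdot))(y)\,\psi_s(k_a(z),y)\,dy\,dz .
\]
Here $E(s)$, the contribution of the segments that cross no section, is entire and bounded on vertical strips.

Put $\psi_b=\psi_s(0,\cdot)$ for $|b|=0$. For $|b|\ge1$ put $\psi_b=\psi_s(z_b,\cdot)-\psi_s(z_{b'},\cdot)$, where $b'$ is $b$ without its first letter. Since $\psi_s$ is Lipschitz in $z$, we have $|\psi_b|\le C|I_b|\|\psi\|_{C^1}$ and
\[
\psi_s(k_a(z),y)=\sum_{b\text{ a proper suffix of }a}\psi_b(y)+O(|I_a|\,\|\psi\|_{C^1}).
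\]
By (\ref{eq:sum}) with $t=1$, the error terms give a series that converges uniformly for $-\gamma'\le\re s\le1$. The other terms add up to
\[
\sum_b\int\psi_b\cdot\L_b\Big(\sum_{n\ge0}\L^nu_s\Big)dy,\qquad u_s=\sum_{|a|=1}\int\L_a(\varphi_s(z,\cdot))\,dz .
\]
We have $\|u_s\|_{C^\theta}\le C(1+|s|)\|\varphi\|_{C^1}$ and $C^\theta\subset H^\kappa\subset C^0$. By Proposition \ref{pp:L} and (\ref{eq:sum}), the resolvent is therefore holomorphic for $-\gamma'\le\re s\le1$, $|\im s|\ge\nu_0$, and in this region
\[
\Big|\int R(s)\varphi\cdot\psi\,dm\Big|\le|s|^C\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\]

So there are finitely many resonances in $\re s\ge-\gamma'$. Decreasing $\gamma'$, we may assume that none satisfies $-\gamma'\le\re s<-\gamma$. With $s_0=-\gamma'-1$, we have
\[
R(s)=\sum_{j<N}\frac{(-X-s_0)^j}{(s-s_0)^{j+1}}+\frac{R(s)(-X-s_0)^N}{(s-s_0)^N}.
\]
For large $N$, the last term is integrable on vertical lines. We invert the Laplace transform and move the contour to $\re s=-\gamma'$. For large $k$ this gives
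\begin{equation}\label{eq:op}
\|\P^t(\varphi-\Pi\varphi)\|_{H^{-k}}\le Ce^{-\gamma't}\|\varphi\|_{H^k},
\end{equation}
where $\Pi$ is the sum of the residues of $R(s)$ in $\re s\ge-\gamma$. The range $\mathcal E$ of $\Pi$ is finite dimensional and invariant, and the eigenvalues of the generator on it are the $s_j$. This proves (\ref{eq:exp}).

Finally, let $W_0$ be the Hilbert space of $u\in H^{-k}$ for which the norm
\[
\Big(\int_0^\infty e^{2\gamma t}\|\P^tu\|_{H^{-k}}^2dt\Big)^{1/2}
\]
is finite. It embeds continuously in $H^{-k}$, it meets $\mathcal E$ only in $0$, and $\|\P^t\|_{W_0}\le e^{-\gamma t}$. By (\ref{eq:op}), the space $W=\mathcal E\oplus W_0$ contains $H^k$ and has the required properties. \qed

\section{Proof of Theorem \ref{th:main2}}

\subsection{Two lemmas on oscillatory integral operators}
We write $\n(\Phi)$ for $\n(\Phi;[0,1]^2)$. Clearly $|\n(\Phi)-\n(\Phi')|\le\sup|\Phi-\Phi'|$, and changes of the variables $z$ and $y$ with bounded distortion change $\n$ by a bounded factor. The next two lemmas concern phases with bounded mixed derivative. They are proved in Appendix \ref{sec:apd2}.

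\begin{lemma}\label{lm:sub}
Suppose $|\partial_z\partial_y\Phi|\le K$ on $I_0\times J_0$. Divide $I_0$ into equal intervals $I$, and $J_0$ into equal intervals $J$, so that $K|I||J|\le1$. Then
\[
\n(\Phi;I_0\times J_0)\le e^4\,\max_I\n(\Phi;I\times J_0)\cdot\max_J\n(\Phi;I_0\times J).
\]
\end{lemma}

\begin{lemma}\label{lm:lin}
For each $\varepsilon>0$, there are $\delta_0,C>0$ such that $\n(\Phi)\le C\Lambda^{-1/2+\varepsilon}$ whenever $|\partial_z\partial_y\Phi-\Lambda|\le\delta_0\Lambda$ on $[0,1]^2$.
\end{lemma}

We will apply them to rough phases as follows. Suppose that $K\ge2$ and
\begin{equation}\label{eq:loglip}
|\Phi[Q]|\le K|Q|(1+\log(1/|Q|))\qquad\text{for all rectangles }Q\subset[0,1]^2 .
\end{equation}
We may assume that $\Phi$ vanishes on the axes. Let $\tilde\Phi$ be its piecewise bilinear interpolation on the grid of mesh $1/\lceil K^{10}\rceil$. On a square $Q$ of the grid, $\partial_z\partial_y\tilde\Phi=\Phi[Q]/|Q|$. Hence
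\begin{equation}\label{eq:smooth}
|\partial_z\partial_y\tilde\Phi|\le CK\log K,\qquad|\Phi-\tilde\Phi|\le CK^{-8}.
\end{equation}

\subsection{From one scale to all scales}
Put
\[
N(H)=\sup_{\phi\in\F}\n(H\phi),\qquad N_0(H)=\sup\{\n(H\phi)\mid\phi\in\F,\ |B(\phi)|\le(\log H)^2\}.
\]
We henceforth fix $0<\varepsilon<1/10$.

\begin{proposition}\label{pp:scale}
For each $C_*$, there is $H_*=H_*(\varepsilon,C_*)$ with the following property. If $C_X\le C_*$ and $N_0(H_0)\le H_0^{-1/2+\varepsilon}$ for one $H_0\ge H_*$, then $\beta(X)\ge1/2-3\varepsilon$.
\end{proposition}

\begin{proof}
In the first three steps, the constants depend only on $\varepsilon$ and $C_*$.

\emph{Step 1.} For large $H$, we claim that
\begin{equation}\label{eq:largeB}
\n(H\phi)\le H^{-1/2+\varepsilon}\qquad\text{if }|B(\phi)|\ge(\log H)^2 .
\end{equation}
We may assume $B>0$. By Lemma \ref{lm:templ}(b), the phase $H\phi$ satisfies (\ref{eq:loglip}) with $K=2HB$, and the mixed derivative of its interpolation is $HB+O(H\log(HB))$. The ratio $\log(HB)/B$ is uniformly small. So Lemma \ref{lm:lin}, applied with $\varepsilon/2$, and (\ref{eq:smooth}) give the claim. In particular $N(H_0)\le H_0^{-1/2+\varepsilon}$.

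\emph{Step 2.} We have
\begin{equation}\label{eq:mono}
N(H')\le2N(H)\qquad\text{for }H'\ge H .
\end{equation}
Indeed, cover $[0,1]$ by $\lceil H'/H\rceil$ subintervals of length $H/H'$ in the variable $z$, and use Lemma \ref{lm:templ}(a) and the Schwarz inequality.

\emph{Step 3.} Define $H_{j+1}=H_j^2(\log H_j)^5$. Suppose $N(H_j)\le H_j^{-\beta_j}$ with $0<\beta_j\le1/2-\varepsilon$. Let $\phi\in\F$ with $|B(\phi)|\le(\log H_{j+1})^2$. Then $H_{j+1}\phi$ satisfies (\ref{eq:loglip}) with $K=CH_j^2(\log H_j)^7$, so its interpolation has mixed derivative $O(H_j^2(\log H_j)^8)$. Hence Lemma \ref{lm:sub} applies when both sides are divided into $k=\lfloor H_j(\log H_j)^5\rfloor$ parts. On each resulting strip, $H_{j+1}\phi$ is equivalent to $(H_{j+1}/k)\phi'$ with $\phi'\in\F$, and $H_{j+1}/k\ge H_j$. By (\ref{eq:smooth}) and (\ref{eq:mono}),
\[
\n(H_{j+1}\phi)\le CH_j^{-2\beta_j}\le(\log H_j)^3H_{j+1}^{-\beta_j}.
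\]
Together with (\ref{eq:largeB}), this gives $N(H_{j+1})\le H_{j+1}^{-\beta_{j+1}}$ with
\[
\beta_{j+1}=\beta_j-3\log\log H_j/\log H_j .
\]
If $H_*$ is large, these losses add up to less than $\varepsilon$. Therefore
\begin{equation}\label{eq:allj}
N(H_j)\le H_j^{-1/2+2\varepsilon}\qquad\text{for all }j\ge0 .
\end{equation}

\emph{Step 4.} Put $t=\min\{\varepsilon,\theta_1/9\}$. For large $\nu$, choose $H=H_j$ in $[\nu^{t/3},\nu^t]$. Identify $Q_0$ with $[0,1]^2$. By (\ref{eq:rect}) and (\ref{eq:smooth}), the interpolation $\tilde\Phi$ of $\nu\Delta_p$ has mixed derivative at most $K=C\nu\log\nu$, and it is within $O(\nu^{-8})$ of $\nu\Delta_p$. Put $k=\lceil H(\log\nu)^2\rceil$.

Let $Q$ be a rectangle with $k/(2K)\le|Q|\le k/K$, and apply Proposition \ref{pp:approx} to it. We have $\nu\delta^2\asymp H\log\nu$, and $\nu\delta^{2+\theta_1}\le1/H$ by the choice of $t$. So (\ref{eq:mono}) and (\ref{eq:allj}) give
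\[
\n(\tilde\Phi;Q)\le CH^{-1/2+2\varepsilon}.
\]

Let $n_i$ be the maximum of $\n(\tilde\Phi;I\times[0,1])$ over the intervals $I$ of the division of $[0,1]$ into $k^i$ equal parts. Suppose $k^{i+1}\le K$. We apply Lemma \ref{lm:sub} to $I\times[0,1]$, dividing $I$ into $k$ parts and $[0,1]$ into $\lceil K/k^{i+1}\rceil$ parts $J$. The rectangles $I\times J$ are of the kind just considered, so $n_i\le CH^{-1/2+2\varepsilon}n_{i+1}$. We use this $\lfloor\log K/\log k\rfloor$ times, which is a bounded number. The result is
\[
n_0\le\nu^{-(1/2-2\varepsilon)(1-t)+o(1)},
\]
uniformly in $p$. Hence $\beta(X)\ge1/2-3\varepsilon$.
\end{proof}

Let $\mathcal R$ be the set of $X\in\X$ such that $N_0(H)<H^{-1/2+\varepsilon}$ for some $C_*>C_X$ and some $H\ge H_*(\varepsilon,C_*)$. The unit frames form a compact set, so $\mathcal R$ is open by Lemma \ref{lm:templ}(c). As $\varepsilon$ is arbitrary, it remains to prove that $\mathcal R$ is dense.

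\subsection{Random time changes}
Fix $X\in\X$ and an integer $\ell\ge3$. Let $\Sigma$ be a finite disjoint union of open disks transversal to $X$, with coordinates $x=(x_1,x_2)$ in which the transversal area is $dx_1dx_2$. We choose $\Sigma$, a compact set $\Sigma'\subset\Sigma$, and $T_0>0$ so that every orbit segment of length $T_0$ meets $\Sigma'$. Take $0<t_0\le1$ such that $(x,t)\mapsto f^t(x)$ embeds $\Sigma\times[0,t_0]$, and take $\varrho\in C_c^\infty(0,t_0)$ with integral $1$. For $\omega\in C_c^\infty(\Sigma)$, we define a function and a horizontal form on $M$, supported in this flow box, by
\[
w=\varrho(t)\,\omega(x),\qquad\eta_\omega=\varrho(t)\,d\omega .
\]

\begin{lemma}\label{lm:time}
If $w>-1$, the Anosov vector field $X_w=X/(1+w)$ preserves $(1+w)m$. Its templates with respect to this volume are $U_e-U_e[\eta_\omega]$ and $V_e-V_e[\eta_\omega]$, where $e$ runs over the frames of $X$.
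\end{lemma}

\begin{proof}
The two flows have the same orbits, weak foliations and transversal area. So their frames correspond by projection along $X$. By the limit formula in (F2), the curves $\gamma^u_e$ of the two flows meet the same orbit at the same parameter.

For $X_w$ we use the form $\alpha+w\,dt$. Its Lie derivative along $X_w$ is $(\eta_X-\eta_\omega)/(1+w)$, while the time element is multiplied by $1+w$. Hence, on a given orbit segment, the integral in (\ref{eq:U}) changes only by the replacement of $\eta_X$ with $\eta_X-\eta_\omega$.

It remains to compare the end points when the integral for $U_e$ is cut off at a large negative time. For the two flows, they lie on strong unstable arcs of small length $h$. These arcs differ by a time shift which is a uniformly smooth function of $hy$. This changes the integral by $h^{-1}G(hy)$ with $G$ bounded in $C^{1+\theta}$, and $(h^{-1}G(h\,\cdot))^\flat=O(h^\theta)$ tends to $0$. The case of $V_e$ is symmetric.
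\end{proof}

Fix an integer $L\ge\ell/\varepsilon$. Let $1/\rho$ be a large integer and put $H=\rho^{-L}$, so that $\rho^\ell\ge H^{-\varepsilon}$. A \emph{cell} is a half-open square $D$ of the coordinate grid of mesh $\rho$ that meets $\Sigma'$. Let $x_D$ be its center and $D^*$ the concentric square of side $3\rho$. Take an even smooth function $g$ supported in $(-3/2,3/2)^2$ and equal to $1$ on $[-1/2,1/2]^2$. We put
\[
\omega_{D,\iota}(x)=(x-x_D)_\iota\;g\Big(\frac{x-x_D}\rho\Big)\quad(\iota=1,2),\qquad
\omega=\rho^\ell\sum_{D,\iota}\xi_{D,\iota}\,\omega_{D,\iota},
\]
where the $\xi_{D,\iota}$ are independent standard Gaussian variables. We write $\eta_{D,\iota}$ for the form associated with $\omega_{D,\iota}$. For unit frames $e,e'$ and $B\in\real$, we consider the random phase
\[
\phi_\xi(z,y)=Bzy+z\,(U_e-U_e[\eta_\omega])(y)+y\,(V_{e'}-V_{e'}[\eta_\omega])(z).
\]

\begin{proposition}\label{pp:moment}
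For each integer $q\ge2$, there is $C$, independent of $e$, $e'$, $B$ and $H$, such that for large $H$
\[
\E\,\n(H\phi_\xi)^{2q}\le(\log H)^C\,H^{2-(1-\varepsilon)(q-1)} .
\]
\end{proposition}

We prove this in the last subsection.

\subsection{The end of the proof}
With probability tending to $1$ as $H\to\infty$, all $|\xi_{D,\iota}|$ are at most $\log H$. In that case $\|\omega\|_{C^\ell}\le C\rho\log H$, which tends to $0$.

By Lemma \ref{lm:templ}(c), we can choose a set of at most $H^{C_2}$ triples $(e,e',B)$, with $C_2$ independent of $q$, that has the following property. When $\|\eta_\omega\|_{C^2}\le1$, each phase $H\phi_\xi$ with $|B|\le(\log H)^2$ is within $1/H$ of the phase of one of these triples. By Proposition \ref{pp:moment}, the probability that $\n(H\phi_\xi)>\frac12H^{-1/2+\varepsilon}$ for one of them is at most
\[
4^q(\log H)^CH^{C_2+3-\varepsilon q}.
\]
This tends to $0$ if $q$ is large. By Lemma \ref{lm:time}, for all large $H=\rho^{-L}$ there is a function $w$ with $\|w\|_{C^\ell}\le C\rho\log H$ such that $X_w$ satisfies $N_0(H)<H^{-1/2+\varepsilon}$ and $C_{X_w}\le C_X+1$.

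Each $\omega_{D,\iota}$ is odd about $x_D$, so $\int w\,dm=0$. By Moser's theorem \cite{Mo}, a smooth diffeomorphism that is $C^{\ell-1}$ close to the identity carries $(1+w)m$ to $m$. It carries $X_w$ to a vector field in $\X$ which has the same templates and is $C^{\ell-2}$ close to $X$. For large $H$ this vector field belongs to $\mathcal R$. Since $\ell$ is arbitrary, $\mathcal R$ is dense. \qed

\subsection{The proof of Proposition \ref{pp:moment}}
We will find bumps $\omega_{D,\iota}$ that move the first template at a given point and leave the templates at other given points almost unchanged. All orbits below are orbits of $X$, so the sets we define are not random.

Let $A$ be a large constant. For $y\in[0,1]$, let $\N(y)$ be the set of cells $D$ such that $D^*$ is met at some time $|t|\le A\log H+1$ by the orbit of $\gamma^u_e(y)$, $\gamma^u_e(0)$ or $\gamma^u_e(1)$. Define $\N'(z)$ in the same way with $\gamma^s_{e'}$. These sets have $O(\log H)$ elements. Since $\|\eta_{D,\iota}\|_{C^2}\le CH^2$, it follows from (\ref{eq:tail}) that
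\begin{equation}\label{eq:far}
\begin{aligned}
|U_e[\eta_{D,\iota}](y)|&\le H^{-3}&&\text{if }D\notin\N(y),\\
|V_{e'}[\eta_{D,\iota}](z)|&\le H^{-3}&&\text{if }D\notin\N'(z).
\end{aligned}
\end{equation}

An \emph{interval of level $j$} is an interval $[k\rho^j,(k+1)\rho^j)\subset[0,1]$ with $k\in\mathbb Z$. For such an interval $J$ with $0\le j<L$, choose a time $t_J$ at which the arc $f^{t_J}\gamma^u_e(J)$ has a fixed small length $c_0$. For $y\in J$, let $D_j(y)$ be the cell containing the first point at which the orbit of $\gamma^u_e(y)$ meets $\Sigma'$ after the time $t_J$. We call $y$ \emph{clean at level $j$} if this orbit meets $D_j(y)^*$ at no other time in
\[
[-A\log H-1,\ t_J+T_0+T_1].
\]
Here $T_1$ is a large constant, chosen after $c_0$. The constant $A$ is so large that $t_J+T_0+T_1+1\le A\log H$.

\begin{lemma}\label{lm:cells}
Let $J$ be an interval of level $j<L$.

{\rm(a)} For each cell $D$, the set $\{y\in J\mid D_j(y)=D\}$ is covered by $C$ intervals of level $j+1$.

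{\rm(b)} The points of $J$ that are not clean at level $j$ are covered by $C\log H$ intervals of level $j+1$.

{\rm(c)} If $y\in J$ is clean at level $j$ and $D=D_j(y)\notin\N(0)$, then $|U_e[\eta_{D,\iota}](y)|\ge C^{-1}\rho^j$ for $\iota=1$ or $2$.
\end{lemma}

\begin{proof}
The crossings of $\Sigma'$ at times in $[t_J,t_J+T_0]$ lie on a bounded number of short curves $x:J\to\Sigma$. By bounded distortion, each of them satisfies
\[
|x(y)-x(y')|\asymp|y-y'|/|J| .
\]
This proves (a).

For (b), suppose first that the other crossing occurs after the time $t_J-T_1$. By the closing lemma, $D_j(y)$ is then within $C\rho$ of one of the finitely many closed orbits of period at most $T_0+T_1+1$. So it is one of a bounded number of cells, and (a) applies. The crossings near $\Sigma'$ at earlier times lie on $O(\log H)$ curves $\tilde x:J\to\Sigma$. If $T_1$ is large, we have $|\tilde x(y)-\tilde x(y')|\le\frac12|x(y)-x(y')|$. Hence the set on which $|x(y)-\tilde x(y)|\le C\rho$ has diameter $O(\rho|J|)$. This proves (b).

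For (c), note that each crossing of $D^*$ by the orbit of $\gamma^u_e(y)$ contributes to (\ref{eq:U}) the derivative of $-\omega_{D,\iota}$ along the transported vector $e^s(y)$. At the time $t_J$ this vector has length $\asymp\rho^j$, by the normalization of frames. So the crossing that defines $D_j(y)$ contributes at least $C^{-1}\rho^j$ in absolute value, for $\iota=1$ or $2$. The gradients of the $\omega_{D,\iota}$ are uniformly bounded. Hence the crossings after the time $t_J+T_0+T_1$ contribute less than half of this amount, if $T_1$ is large. There is no other contribution from times $|t|\le A\log H$, and the remaining times contribute at most $H^{-3}$.
\end{proof}

Let $T$ be the operator on $L^2[0,1]$ with kernel $e^{iH\phi_\xi(z,y)}$. The two templates depend on the same variables $\xi_{D,\iota}$, and our first task is to separate them.

\emph{Step 1. Separation of the two templates.}
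Let $n=O(\log H)$ be a bound for $n(z)=\#\N'(z)$, with $n\ge2$. Enumerate $\N'(z)$ measurably as $D'_1(z),\dots,D'_{n(z)}(z)$. We multiply the kernel by
\[
1=\prod_{j=0}^{L-1}\Big(\one[D_j(y)\notin\N'(z)]+\sum_{l=1}^{n}\one[\,l\le n(z),\ D_j(y)=D'_l(z)\,]\Big)
\]
and expand. There are $(n+1)^L$ terms. Each is given by a set $S$ of levels and by indices $(l_j)_{j\in S}$.

For one such term, we sort $y$ by the values of $(D_j(y))_{j\in S}$, and $z$ by the values of $(D'_{l_j}(z))_{j\in S}$. The operator becomes an orthogonal direct sum over the common value $(D_j)_{j\in S}$. There are at most $(C\rho^{-2})^L\le CH^2$ summands.

To treat the levels outside $S$, let $\G$ be a random set of cells, independent of $\xi$, containing each cell independently with probability $1/n$. Let $s(y)\le L$ be the number of distinct cells $D_j(y)$ with $j\notin S$. Then
\begin{multline*}
\one[D_j(y)\notin\N'(z)\text{ for all }j\notin S]\\
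=n^{s(y)}(1-1/n)^{-n(z)}\,\mathbb P\big(D_j(y)\in\G\text{ for all }j\notin S,\ \ \N'(z)\cap\G=\emptyset\big).
\end{multline*}
The first two factors on the right are multipliers bounded by $n^L$ and $4$. So each summand is, up to these multipliers, an average over $\G$ of operators $\one_YT\one_Z$, where
\[
Y=\{y\mid D_j(y)=D_j\text{ for }j\in S,\ \ D_j(y)\in\G\text{ for }j\notin S\}
\]
and $\N'(z)\cap\G=\emptyset$ for all $z\in Z$. By Jensen's inequality, it suffices to prove
\begin{equation}\label{eq:piece}
\E\,\|\one_YT\one_Z\|^{2q}\le(\log H)^CH^{-(1-\varepsilon)(q-1)}
\end{equation}
uniformly in $S$, $(D_j)$, $\G$ and $Z$, the expectation being taken over $\xi$.

\emph{Step 2. The moments.}
We bound the norm by the Schatten norm of order $2q$, whose $2q$-th power is
\[
\int_{Y^q\times Z^q}\exp\Big(iH\sum_{k=1}^q\big(\phi_\xi(z_k,y_k)-\phi_\xi(z_{k+1},y_k)\big)\Big)\,d\mathbf y\,d\mathbf z,\qquad z_{q+1}=z_1 .
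\]
Put $u_k=z_k-z_{k+1}$. The exponent is affine in $\xi$, and the coefficient of $-i\xi_{D,\iota}$ is
\[
\Gamma_{D,\iota}=H\rho^\ell\sum_{k=1}^q\Big(u_k\,U_e[\eta_{D,\iota}](y_k)+y_k\big(V_{e'}[\eta_{D,\iota}](z_k)-V_{e'}[\eta_{D,\iota}](z_{k+1})\big)\Big).
\]
The expectation of the integrand has absolute value $\exp(-\frac12\sum\Gamma_{D,\iota}^2)$. Up to an error $e^{-(\log H)^2/2}$, the left side of (\ref{eq:piece}) is therefore bounded by the volume of the set
\[
\Omega=\{(\mathbf y,\mathbf z)\in Y^q\times Z^q\mid|\Gamma_{D,\iota}|\le\log H\text{ for all }D,\iota\}.
\]

Given $\mathbf y\in Y^q$ and $2\le i\le q$, let $j_i$ be the least level $j\notin S$ such that $y_i$ is clean at level $j$ and
\[
D_j(y_i)\notin\N(y_1)\cup\dots\cup\N(y_{i-1}).
\]
Put $j_i=L$ if there is no such level. Fix $y_1,\dots,y_{i-1}$. At each level $j<j_i$, either $D_j(y_i)$ is one of $O(\log H)$ given cells, or $y_i$ is not clean. By Lemma \ref{lm:cells}(a),(b), the points $y_i\in Y$ with a given value of $j_i$ have measure at most $(C\rho\log H)^{j_i}$. Integrating in the order $y_q,\dots,y_1$, we see that the $\mathbf y$ with given $(j_2,\dots,j_q)$ have volume at most
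\begin{equation}\label{eq:yvol}
\prod_{i=2}^q(C\rho\log H)^{j_i}.
\end{equation}

Now fix $\mathbf y$ and suppose $j_i<L$. Let $D=D_{j_i}(y_i)$. Since $\N(0)\subset\N(y_1)$, Lemma \ref{lm:cells}(c) applies and gives an index $\iota$. The pair $(D,\iota)$ does not depend on $\mathbf z$. We have $D\in\G$, so $D\notin\N'(z_k)$ for all $k$, and $D\notin\N(y_k)$ for $k<i$. By (\ref{eq:far}),
\[
\Gamma_{D,\iota}=H\rho^\ell\Big(\sum_{k\ge i}u_k\,U_e[\eta_{D,\iota}](y_k)+O(H^{-3})\Big),
\]
and the coefficient of $u_i$ in the sum is at least $C^{-1}\rho^{j_i}$ in absolute value. So, on $\Omega$ and for given $u_{i+1},\dots,u_q$, the variable $u_i$ lies in an interval of length
\[
C(\log H)\,H^{-(1-\varepsilon)}\rho^{-j_i}.
\]
This is trivially true also when $j_i=L$, because $\rho^{-L}=H$. The variables $(z_1,u_2,\dots,u_q)$ are coordinates for $\mathbf z$ with Jacobian $1$. Hence the section of $\Omega$ over $\mathbf y$ has volume at most
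\[
\prod_{i=2}^qC(\log H)\,H^{-(1-\varepsilon)}\rho^{-j_i}.
\]
We multiply this by (\ref{eq:yvol}). The powers of $\rho$ cancel, and summing over the $(L+1)^{q-1}$ values of $(j_2,\dots,j_q)$ gives (\ref{eq:piece}). \qed

\appendix

\section{Proof of Theorem \ref{th:zeta}}\label{sec:apd1}
We pass from $\L$ to periodic orbits by the telescoping argument of Ruelle \cite{Ru}. Since $\beta(X)\le1/2$, we can take $\kappa<1$ so close to $1$ that $\sigma(\vartheta,\kappa-1/2)<\sigma_0$.

For each word $b$, choose a point $y_b$ in the image of $g_b$. If $|b|\ge1$ and the first and last letters of $b$ agree, we take the fixed point of $g_b$. The zeta function of the symbolic flow is $\exp\sum_nZ_n/n$, where $Z_n=\sum_{|b|=n}G_b(y_b)$. (The words with different first and last letters contribute $0$.) Put
\[
Z_{n,k}=\sum_{|b|=k}(\L^{n-k}G_b)(y_b),\qquad0\le k\le n,
\]
so that $Z_{n,n}=Z_n$. Let $b^-$ be $b$ without its last letter. Since $\L G_a=\sum_{b^-=a}G_b$, we have
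\[
Z_{n,k}-Z_{n,k-1}=\sum_{|b|=k}\big((\L^{n-k}G_b)(y_b)-(\L^{n-k}G_b)(y_{b^-})\big).
\]
Here $|y_b-y_{b^-}|\le C|I_b|$ and $\|G_b\|_{H^\kappa}\le C|s|\,|I_b|^\vartheta e^{-(\re s)r_b(0)}$. We use Proposition \ref{pp:L} and the embedding $H^\kappa\subset C^{\kappa-1/2}$. The difference above is then at most
\[
|s|^Ce^{-\tau(n-k)}\sum_{|b|=k}|I_b|^{\vartheta+\kappa-1/2}e^{-\sigma_0r_b(0)},
\]
and the last sum decays exponentially in $k$ by (\ref{eq:rate}). Also $|Z_{n,0}|\le|s|^Ce^{-\tau n}$. So $Z_n$ decays exponentially, locally uniformly for $\sigma_0\le\re s\le\sigma_1$ and $|\im s|\ge\nu_0$. We take $\sigma_1$ in the half-plane of absolute convergence, and the claim follows for the symbolic zeta function.

A closed orbit that meets the boundary of a section lies in one of finitely many weak stable or unstable leaves. So there are finitely many such orbits, and all the others are coded exactly once. The two zeta functions therefore differ by finitely many Euler factors. Their zeros and poles lie in $\re s\le-\vartheta\chi_{\min}<\sigma_0$. \qed

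\section{Proofs of Lemmas \ref{lm:sub} and \ref{lm:lin}}\label{sec:apd2}

\begin{proof}[Proof of Lemma \ref{lm:sub}]
For $z,z'\in I$ and $y,y'\in J$, write
\[
\Phi(z,y)=\Phi(z',y)-\Phi(z',y')+\Phi(z,y')+R .
\]
Let $\hat z,\hat y\in[0,1]$ denote the relative positions of $z$ in $I$ and of $y$ in $J$. Then
\[
R=\iint_{[0,1]^2}(\one_{s<\hat z}-\one_{s<\hat z'})(\one_{t<\hat y}-\one_{t<\hat y'})\,\mu_{I,J}(s,t)\,ds\,dt,
\]
where $\mu_{I,J}$ is the rescaled mixed derivative, so that $|\mu_{I,J}|\le1$. We expand $e^{iR}$ in its power series. This expresses $e^{iR}$ as an integral of products
\[
A_1(\hat z)\,A_2(\hat z')\,A_3(\hat y)\,A_4(\hat y')\,c_{I,J}
\]
whose five factors are bounded by $1$, with respect to a measure of total mass $e^4$. The measure and the functions $A_i$ do not depend on $I$ or $J$.

We insert this in the kernel and average over $z'\in I$ and $y'\in J$. The operator corresponding to one product is the composition of the following three maps:
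\begin{align*}
v(I,y')&=\avg_{z\in I}\ e^{i\Phi(z,y')}A_1(\hat z)u(z)&&(y'\in J_0),\\
v'(z',J)&=\avg_{y'\in J}\ e^{-i\Phi(z',y')}A_2(\hat z')A_4(\hat y')\,c_{I,J}\,v(I,y')&&(z'\in I),\\
v''(y)&=A_3(\hat y)\avg_{z'\in I_0}\ e^{i\Phi(z',y)}v'(z',J)&&(y\in J).
\end{align*}
We measure each function by its mean square over all its variables. The three maps then have norms at most $\max_I\n(\Phi;I\times J_0)$, $1$ and $\max_J\n(\Phi;I_0\times J)$ respectively.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:lin}]
We may assume $\varepsilon<1/2$. Choose an integer $k$ with $6e^4\le k^\varepsilon$, and put $\delta_0=k^{-3/2}$. Let $n(\Lambda)\le1$ be the supremum of $\n(\Phi)$ over the phases in the statement. Such a phase is equivalent to one within $\delta_0\Lambda$ of $\Lambda zy$. By Plancherel's theorem,
\[
n(\Lambda)\le(2\pi/\Lambda)^{1/2}+\delta_0\Lambda\le6k^{-1/2}\qquad\text{for }k/3\le\Lambda\le k/2 .
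\]
For $\Lambda\ge k$, we apply Lemma \ref{lm:sub}, dividing the two sides into $k$ and $\lceil2\Lambda/k\rceil$ parts. Since $\Lambda/\lceil2\Lambda/k\rceil$ lies in $[k/3,k/2]$, we get
\[
n(\Lambda)\le6e^4k^{-1/2}\,n(\Lambda/k)\le k^{-1/2+\varepsilon}\,n(\Lambda/k).
\]
Iteration gives $n(\Lambda)\le k^{1/2}\Lambda^{-1/2+\varepsilon}$.
\end{proof}

\end{document}
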